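\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbF}{{\mathbb{F}}}
\newcommand{\bbG}{{\mathbb{G}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\Ql}{{\bar{\mathbb{Q}}_{\ell}}}
\newcommand{\Qp}{{\bar{\mathbb{Q}}_{p}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\fh}{{\mathfrak{h}}}

\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\Out}{{\mathrm{Out}}}
\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\ch}{{\mathrm{ch}}}
\newcommand{\cm}{{\mathrm{cm}}}

\begin{document}
\title{Realizing all reductive groups as monodromy groups of motives}
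\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\ell$ be a prime and $G$ a reductive group over $\Ql$, not necessarily connected. We say that $G$ \emph{occurs} over a number field $K$ if it is the Zariski closure of the image of an $\ell$-adic representation of $\Gal(\bar K/K)$ found in the cohomology of smooth projective varieties. In this paper we prove that every $G$ occurs over some CM field, for every $\ell$ (Theorem \ref{T:all}). For connected groups the field can be fixed in advance. If $K$ contains a CM field, and $K^{\cm}$ is the largest one, then a connected $G$ occurs over $K$ if and only if its center has dimension at most $1+[K^{\cm}:\bbQ]/2$ (Theorem \ref{T:connected}). For example, all connected semisimple groups occur over $\bbQ(i)$.

This is the inverse Galois problem for motives, which goes back to Serre \cite[\S 8]{Se3}. Serre singled out $G_2$ and $E_8$. The group $G_2$ was realized by Dettweiler and Reiter \cite{DR}, and $E_8$ and the adjoint form of $E_7$ by Yun \cite{Yu}. The group $E_6$ was realized over every CM field by Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis \cite{BC}, and $Spin_n$, for $n\equiv 0,\pm 1 \pmod 8$, by Tang \cite{Ta2}. Deformation theory gives representations with dense image in many more groups \cite{Pa, Ta1, FKP}, but it does not show that they come from algebraic varieties. We know of no earlier realization of the simply connected $E_7$, or of $Spin_8$ extended by triality. As in \cite{BC}, our results concern the $\ell$-adic monodromy group; its equality with the motivic Galois group would follow from the Tate conjecture. We do not decide which groups occur over $\bbQ$.

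Our strategy is that of \cite{BC}: lift a representation with values in the normalizer of a torus, and apply potential automorphy. There are three difficulties in carrying it out for an arbitrary group. 1) The lifting theorems require complex conjugation to act as the Chevalley involution $\theta$. In a simply connected group, such as $E_7$, it may happen that $\theta$ is inner but is not induced by an element of order $2$. In Section 4 we adjoin $\theta$ as a new component even when it is inner. This handles all types with a non-trivial center, and all their outer automorphisms, at once. 2) The lifting works at a large prime $p$ only, and the group has to be recognized at $\ell$. A criterion valid for all these types is proved in Section 3 and applied in Section 5. 3) The groups $G_2$, $F_4$ and $E_8$ have no minuscule representations. In Section 6 they are obtained from known rigid triples and a theorem of F\ae rgeman \cite{Fa}. The pieces are put together in Section 7.

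\section{Motivic representations}

For a number field $K$ write $\Gal_K=\Gal(\bar K/K)$. CM fields are totally imaginary. All Galois representations are continuous. The prime $\ell$ is arbitrary, and fixed throughout.

\begin{definition}
A representation of $\Gal_K$ over $\Ql$ is motivic if it is a subquotient of a finite sum of spaces $H^i(X_{\bar K},\Ql)(j)$, with $X$ smooth and projective over $K$. A homomorphism $\rho:\Gal_K\to G(\Ql)$ is motivic if $r\circ\rho$ is motivic for every algebraic representation $r$ of $G$. The group $G$ occurs over $K$ if there is a motivic $\rho$ with Zariski dense image.
\end{definition}

By the K\"unneth formula and Poincar\'e duality, motivic representations are stable under tensor products and duals. Hence it suffices to test one faithful $r$. They are also stable under restriction and induction, since $X$ need not be geometrically connected. A representation embeds in the induction of its restriction, so \emph{the property of being motivic can be checked after a finite extension of $K$}. The $\ell$-adic characters attached to algebraic Hecke characters are motivic, by the theory of complex multiplication \cite[Chapter I]{Sc}.

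If $G$ occurs over $K$, then so does every quotient of $G$. The extension of $K$ cut out by $\Gal_K\to G/G^{\circ}$ will be called the \emph{component field}. A closed subgroup of finite index in $G$ occurs over a subfield of the component field, and $G$ itself occurs over every extension linearly disjoint from the component field.

\begin{lemma}\label{L:product}
Let $G_1$ and $G_2$ be reductive groups that occur over $K$ with linearly disjoint component fields. If their Lie algebras have no common non-zero quotient, then $G_1\times G_2$ occurs over $K$.
\end{lemma}
\begin{proof}
By Goursat's lemma for Lie algebras, the closure of the image contains $G_1^{\circ}\times G_2^{\circ}$. It meets every component by the assumption on the fields.
\end{proof}

\begin{lemma}\label{L:tori}
\begin{enumerate}
\item Assume that $K$ contains a CM field. Then $\bbG_m^r$ occurs over $K$ if and only if $r\leq 1+[K^{\cm}:\bbQ]/2$.
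\item Let $K_0$ be an imaginary quadratic field and $M/\bbQ$ a totally real Galois extension with group $S_r$. Then $\bbG_m\wr S_r$ occurs over $K_0$, with component field $MK_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A motivic character is Hodge--Tate, so it comes from an algebraic Hecke character. The infinity types of these form a lattice of rank $1+[K^{\cm}:\bbQ]/2$. For both facts see \cite[Chapters II and III]{Se1} and \cite{Sc}. Now $r$ such characters have dense image in $\bbG_m^r$ if and only if their infinity types are linearly independent. This proves (1).

For (2), let $F\subseteq M$ be the field fixed by $S_{r-1}$, and let $\tau$ be a complex embedding of $FK_0$. Take a Hecke character of $FK_0$ of infinity type $\tau-\bar\tau$ and induce it to $K_0$. Its $r$ conjugates have the infinity types $\tau_i-\bar\tau_i$, where $\tau_i$ are the embeddings that agree with $\tau$ on $K_0$. These are linearly independent.
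\end{proof}

\section{Minuscule weights}

In Sections 3--5, $H$ is a split, simply connected, semisimple group with no factor of type $G_2$, $F_4$ or $E_8$. Fix a pinning. Let $T$ be the maximal torus, $R$ the set of roots, $W$ the Weyl group and $\fh$ the Lie algebra.

Consider the minuscule fundamental weights attached to the \emph{end} nodes of the Dynkin diagram. Let $r_j:H\to GL(V_j)$, $j\in J$, be the corresponding representations, and $\Omega_j$ the set of weights of $V_j$. Each $r_j$ factors through one simple factor:
\[
\begin{array}{|c||c|c|c|c|c|c|}
\hline \text{type} & A_n & B_n & C_n & D_n & E_6 & E_7\\
\hline V_j & \text{std},\ \text{std}^{\vee} & \text{spin} & \text{std} & \text{std},\ \text{spin}^{\pm} & 27,\ 27^{\vee} & 56\\
\hline
\end{array}
\]
Each $\Omega_j$ is a single $W$-orbit, and the weights have multiplicity one. The sum of the $V_j$ is a faithful representation of $H$. The group $\Out(H)$ permutes the $V_j$, and this action on $J$ is faithful.

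\begin{lemma}\label{L:solvable}
There is a solvable subgroup of $W$ that is transitive on every $\Omega_j$.
\end{lemma}
\begin{proof}
We may assume that $H$ is simple. In type $A_n$ take the group generated by an $(n+1)$-cycle. In types $B_n$, $C_n$ and $D_n$ take the group generated by an $n$-cycle and the sign changes contained in $W$. In type $E_6$ take a Sylow $3$-subgroup, as in \cite{BC}; it is transitive because $27$ is a power of $3$. In type $E_7$ the representation restricts to $\wedge^2\oplus\wedge^6$ on the subgroup of type $A_7$. The solvable group $AGL_1(8)\subset S_8$ is $2$-transitive, so we can take $AGL_1(8)\times\{\pm 1\}$.
\end{proof}

We now work over an algebraically closed field of characteristic $0$. For $g=(g_j)$ in $\prod_j GL(V_j)$ let $\ch(g)$ be the tuple of characteristic polynomials of the $g_j$. The next proposition recognizes $H$ from these polynomials and one regular nilpotent element. Arguments of this kind are used for $G_2$ in \cite[Corollary 7.3]{MS} and for $E_6$ in \cite{BC}. The first step of the proof is due to Serre.

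\begin{prop}\label{P:recognize}
Let $G\subseteq\prod_j GL(V_j)$ be a reductive subgroup, not assumed to be connected. Assume that:
\begin{enumerate}
\item $\ch(G)$ and $\ch(H)$ have the same Zariski closure.
\item The Lie algebra of $G$ contains a nilpotent element $N$ whose Jordan type on each $V_j$ is that of a regular nilpotent element of $\fh$.
\end{enumerate}
Then there is an isomorphism $H\to G$ under which the action of $G$ on $V_j$ becomes equivalent to $r_j$, for every $j$.
\end{prop}
\begin{proof}
Let $T'$ be a maximal torus of $G$. The map $\ch$ is finite on diagonal matrices, so $\ch(H)=\ch(T)$ and $\ch(G^{\circ})=\ch(T')$ are closed and irreducible. A fixed power of every element of $G$ lies in $G^{\circ}$. Hence $\ch(G)$ has the same dimension as $\ch(T')$, and (1) gives $\ch(T')=\ch(T)$. If both tori are diagonalized, it follows that $T'$ is obtained from $T$ by permuting the coordinates in each $V_j$. After a conjugation we may assume that $T'=T$.

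The quadratic form
\[
Q(h)=\sum_{j}\sum_{\omega\in\Omega_j}\omega(h)^2
\]
on the real span of the cocharacters of $T$ is positive definite. It is invariant under the Weyl groups of both $H$ and $G^{\circ}$.

We claim that every root $\alpha$ of $G^{\circ}$ is in $R$. The reflection $s_{\alpha}$ preserves each $\Omega_j$. Thus it preserves the character space of each simple factor of $H$, and it acts non-trivially on just one of them. If that factor has type $B_n$ or $C_n$, then $s_{\alpha}$ is a symmetry of a cube or of a cross-polytope, so it lies in $W$. Suppose that the factor is simply laced. The differences of elements of $\Omega_j$ generate its root lattice, whose shortest non-zero vectors are the roots. Hence $s_{\alpha}$ is an automorphism of the root system. It fixes every $\Omega_j$, and $\Out(H)$ is faithful on $J$, so again $s_{\alpha}\in W$. Therefore $s_{\alpha}=s_{\beta}$ for some $\beta\in R$.

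Choose $j$ and $\omega\in\Omega_j$ moved by this reflection. Since $\omega$ is minuscule, $s_{\beta}\omega=\omega\pm\beta$. On the other hand, $\Omega_j$ contains the whole $\alpha$-string from $\omega$ to $s_{\alpha}\omega$. As $\Omega_j$ lies on a sphere, the string has two elements. Thus $\alpha=\pm\beta$, as claimed. The coroots agree as well, since the reflections do.

Let $R'\subseteq R$ be the set of roots of $G^{\circ}$, with the induced positive system. Let $h_0$ and $h_0'$ be the sums of the positive coroots of $R$ and $R'$. Let $h$ be the $R'$-dominant cocharacter attached to $N$ by the Jacobson--Morozov theorem. The Jordan types determine the eigenvalues of $h$, so $Q(h)=Q(h_0)$ by (2). The simple roots of $R'$ take values at most $2$ on $h$. Hence $h_0'-h$ and $h_0'+h$ are dominant elements in the span of the coroots of $R'$. Their inner product is non-negative, that is, $Q(h)\leq Q(h_0')$. If $R'\neq R$, then
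\[
Q(h_0)=(h_0,h_0)>(h_0,h_0')\geq (h_0',h_0')=Q(h_0').
\]
Here the first inequality holds because $h_0-h_0'$ is a non-empty sum of positive coroots, and the second because $h_0-h_0'$ is $R'$-dominant. This is a contradiction, so $R'=R$. Thus there is an isomorphism $H\to G^{\circ}$ which is the identity on $T$. Comparing weights, it identifies the action on $V_j$ with $r_j$.

Finally, let $g\in G$. Conjugation by $g$ fixes the class of every $V_j$, so it is an inner automorphism of $G^{\circ}$. After multiplying $g$ by an element of $G^{\circ}$, we may assume that it is a scalar on each $V_j$. Since $\ch(g)\in\ch(T)$, we get $g\in T$. Hence $G$ is connected.
\end{proof}

\section{Adjoining the Chevalley involution}

Let $e_{\alpha},f_{\alpha}$, for $\alpha$ simple, be the Chevalley generators of $\fh$. Let $\theta$ be the involution of $H$ such that $\theta(e_{\alpha})=-f_{\alpha}$. It inverts $T$ and commutes with the pinned automorphisms. It fixes the elements
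\[
n_{\alpha}=\exp(e_{\alpha})\exp(-f_{\alpha})\exp(e_{\alpha})=\exp(-f_{\alpha})\exp(e_{\alpha})\exp(-f_{\alpha}).
\]
These generate the Tits group, an extension of $W$ by $T[2]$. Since $\theta$ interchanges opposite root spaces, in any characteristic other than $2$ we have
\begin{equation}\label{E:odd}
\dim\fh^{\theta}=|R|/2.
\end{equation}

\begin{lemma}\label{L:form}
In characteristic $0$, each $V_j$ has a non-degenerate symmetric bilinear form such that $\langle r_j(g)x,r_j(\theta(g))y\rangle=\langle x,y\rangle$ for all $g\in H$.
\end{lemma}
\begin{proof}
The representation $r_j\circ\theta$ has the same weights as the dual of $r_j$. Hence a non-degenerate form with this invariance exists. It is unique up to a scalar, so it is symmetric or alternating. Taking $g\in T$ shows that distinct weight spaces are orthogonal. The weight spaces are lines, so the form is not alternating.
\end{proof}

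Note that the form is symmetric even when $V_j$ is a symplectic representation of $H$.

Let $\Gamma$ be a group of pinned automorphisms of $H$, and put
\[
\cH=H\rtimes(\Gamma\times\langle\theta\rangle).
\]
Here $\theta$ lies outside the identity component, whether or not it acts as an inner automorphism. For $SL_n$ and $\Gamma=1$ this is a variant of the group $\mathcal G_n$ of Clozel, Harris and Taylor \cite{CHT}.

Let $W_0\subseteq W$ be a $\Gamma$-stable subgroup that is transitive on every $\Omega_j$, and let $\tilde W_0$ be its inverse image in the Tits group. Fix an odd integer $m$ such that, for each $j$, the weights in $\Omega_j$ have distinct restrictions to $T[m]$. Then
\[
\Phi=T[m]\rtimes\big((\tilde W_0\rtimes\Gamma)\times\langle\theta\rangle\big)
\]
is a finite subgroup of $\cH$. The group $\Phi\cap H=T[m]\tilde W_0$ acts absolutely irreducibly on each $V_j$, in characteristic $0$ and modulo every prime not dividing $|\Phi|$.

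\begin{prop}\label{P:artin}
Let $M_0/F$ be a Galois extension of totally real fields with group $\tilde W_0\rtimes\Gamma$. Let $K$ be a CM quadratic extension of $F$. Then there is a surjection $\rho_0:\Gal_F\to\Phi$ that sends every complex conjugation to a conjugate of $\theta$ under $T[m]$, and such that the fixed field of $\rho_0^{-1}(H)$ is the CM field
\[
L=K\cdot M_0^{\tilde W_0}.
\]
\end{prop}
\begin{proof}
The extension $M_0K/F$ has the group $(\tilde W_0\rtimes\Gamma)\times\langle\theta\rangle$, and every complex conjugation is equal to $\theta$ in it. Over a number field, a split embedding problem with abelian kernel has a surjective solution \cite[\S 9.6]{NSW}. This gives $\rho_0$. A complex conjugation is sent to $t\theta$ with $t\in T[m]$. Since $m$ is odd, $t=s^2$ with $s\in T[m]$, and $t\theta=s\theta s^{-1}$.
\end{proof}

\section{Lifting and changing the prime}

We need two theorems from the literature. The first is due to Fakhruddin, Khare and Patrikis \cite[Theorem A]{FKP}, and extends a method of Ramakrishna. It allows disconnected groups. We state it for $\cH$.

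\begin{theorem}\label{T:FKP}
Let $F$ be totally real. Let $\mathcal O$ be the ring of integers in a finite extension of $\bbQ_p$, and $k$ its residue field. Let $\bar\rho:\Gal_F\to\cH(k)$ be unramified outside a finite set $S$ of finite places containing those above $p$. Let $L$ be the fixed field of $\bar\rho^{-1}(H(k))$. Assume that $p$ and $[L(\zeta_p):L]$ exceed a constant depending only on $\cH$, and that:
\begin{enumerate}
\item Every complex conjugation fixes a subspace of $\fh_k$ of dimension $|R|/2$.
\item $\bar\rho(\Gal_{L(\zeta_p)})$ lies in no proper parabolic subgroup of $H_{\bar k}$.
\item For every $v\in S$ we are given a lift $\rho_v:\Gal_{F_v}\to\cH(\mathcal O)$. If $v\mid p$ it is de Rham, with regular Hodge--Tate cocharacters.
\end{enumerate}
Then, after a finite extension of $\mathcal O$, there is a lift $\rho:\Gal_F\to\cH(\mathcal O)$, unramified almost everywhere, such that the Zariski closure of its image contains $H$. Moreover, for $v\in S$, we can require that $\rho|_{\Gal_{F_v}}$ be congruent to a conjugate of $\rho_v$ modulo any given power of $p$. We can also require that it lie on a given irreducible component, containing $\rho_v$, of the local lifting space. For $v\mid p$ this is the space of lifts with the inertial and Hodge types of $\rho_v$.
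\end{theorem}

For the second, recall from \cite[\S 1.4]{BLGGT} that a local $p$-adic representation is \emph{potentially diagonalizable} if, over a finite extension, it is crystalline and lies on the same irreducible component of the crystalline lifting space as a sum of characters.

\begin{theorem}[\cite{BLGGT}, \cite{Sh}]\label{T:auto}
Let $L$ be a CM field, $n\geq 2$, and $p\geq 2(n+1)$ a prime with $\zeta_p\notin L$. Let $r:\Gal_L\to GL_n(\Qp)$ be unramified almost everywhere. Assume that:
\begin{enumerate}
\item For every complex conjugation $c$ there is a non-degenerate symmetric form with $\langle r(\sigma)x,r(c\sigma c)y\rangle=\langle x,y\rangle$ for all $\sigma\in\Gal_L$.
\item At the places above $p$, $r$ is potentially diagonalizable. At each embedding of $L$, any two of its $n$ Hodge--Tate weights differ by at least $2$.
\item The reduction of $r$ is irreducible on $\Gal_{L(\zeta_p)}$.
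\end{enumerate}
Then $r$ belongs to a strictly compatible system of semisimple representations of $\Gal_L$, and every member of the system is motivic.
\end{theorem}
\begin{proof}
Condition (1) says that $r$ is polarized and totally odd, the multiplier being the quadratic character of $L$ over its maximal totally real subfield. The compatible system is given by \cite[Theorem 5.5.1]{BLGGT}. By \cite[Theorem 4.5.1]{BLGGT}, over a finite CM extension it is attached to a regular algebraic, polarized, cuspidal representation $\Pi$ of $GL_n$. A twist of $\Pi$ by an algebraic Hecke character is conjugate self-dual. By (2) its weight is slightly regular in the sense of Shin. For such $\Pi$, Shin \cite[\S\S 6--7]{Sh} constructs the Galois representations, after a solvable base change and up to an algebraic character, as subquotients of the cohomology of a compact unitary Shimura variety. The coefficient system is cut out, up to a Tate twist, from the cohomology of an abelian scheme. Thus each member becomes motivic over a finite extension of $L$, and this suffices.
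\end{proof}

\begin{prop}\label{P:main}
Keep the notation of Proposition \ref{P:artin}. There is a reductive group $\cH'$ over $\Ql$, with identity component $H$, that occurs over $F$ with component field $L$. It has the same image in $\Out(H)$ as $\cH$.
\end{prop}
\begin{proof}
Let $M/F$ be the extension cut out by $\rho_0$. Choose a large prime $p$, unramified in $M/\bbQ$ and prime to $|\Phi|$. We view $\Phi$ as a subgroup of $\cH(\mathcal O)$, for a sufficiently large $p$-adic ring $\mathcal O$ with maximal ideal $\mathfrak m$. Let $\bar\rho$ be the reduction of $\rho_0$. Then $[L(\zeta_p):L]=p-1$ and $\rho_0(\Gal_{L(\zeta_p)})=\Phi\cap H$. So every $r_j\circ\bar\rho$ is absolutely irreducible on $\Gal_{L(\zeta_p)}$. This implies condition (2) of Theorem \ref{T:FKP}. Condition (1) is \eqref{E:odd}.

\vskip 5pt
\emph{Local lifts.} Choose a place $v_0\nmid p\ell$ of $F$ that splits completely in $M(\zeta_p)$. Let $S$ consist of $v_0$, the places above $p$, and the places ramified in $M$. At the last ones take $\rho_v=\rho_0|_{\Gal_{F_v}}$.

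At $v_0$ the representation $\bar\rho$ is trivial. The norm $q$ of $v_0$ has a square root in $1+p\bbZ_p$. Let $N_0=\sum_{\alpha}e_{\alpha}$, the sum over the simple roots, and let $h_0$ be the sum of the positive coroots. Send a Frobenius element to $h_0(\sqrt q)$, and a generator $\tau$ of tame inertia to $\exp(pN_0)$. Conjugation by the first element raises the second to the power $q$, so this defines a lift $\rho_{v_0}$.

Now let $v\mid p$, and let $w$ be a place of $M$ above $v$. Fix a regular cocharacter $\mu$ of $T$ that is injective on every $\Omega_j$. The conjugates of $\mu$ under $\Phi$ have the same properties. Let $e\geq 2$ be the order of the multiplicative group of the residue field of $M_w$. For each embedding $F_v\to\Qp$ choose one extension to $M_w$. Let $\chi$ be the $e$-th power of the product of the Lubin--Tate characters of $M_w$ for the chosen embeddings. Then $\chi:\Gal_{M_w}\to 1+\mathfrak m$ is crystalline. Its Hodge--Tate weight is $e$ at the chosen embeddings and $0$ at the others.

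Let $\Gal_{F_v}$ act on $T$ through $\rho_0$. Let $a$ be a cocycle of $\Gal_{F_v}$, with values in the kernel of $T(\mathcal O)\to T(k)$, that represents the corestriction of $\mu\circ\chi$. Then $\rho_v=a\cdot\rho_0$ is a lift of $\bar\rho|_{\Gal_{F_v}}$, and
\[
\rho_v|_{\Gal_{M_w}}=\prod_{\sigma\in\Gal(M_w/F_v)}\sigma(\mu)\circ\chi^{\sigma}.
\]
This is crystalline with values in $T$. At a given embedding of $M_w$ exactly one factor has a non-zero weight. Hence every Hodge--Tate cocharacter of $\rho_v$ has the form $e\cdot\sigma(\mu)$, and is regular. The potentially crystalline locus is a union of components of the local lifting space. We choose one of these components through $\rho_v$.

Theorem \ref{T:FKP} now gives $\rho:\Gal_F\to\cH(\mathcal O)$ such that $\rho(\Gal_L)$ is Zariski dense in $H$. We take $\rho$ very close to a conjugate of $\rho_{v_0}$ at $v_0$. It is tame there, since its image is pro-$p$. The element $\rho(\tau)$ is conjugate to its $q$-th power, so its eigenvalues are roots of unity of bounded order. Being close to $1$, they are equal to $1$. Since regularity is an open condition, $\rho(\tau)$ is a regular unipotent element.

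\vskip 5pt
\emph{Automorphy.} We check that Theorem \ref{T:auto} applies to $r_j\circ\rho|_{\Gal_L}$. Condition (3) was noted above. For (2), restrict to $\Gal_{M_w}$ and compose with $r_j$. This maps the chosen component into one irreducible component of a crystalline lifting space for $GL(V_j)$. That component contains $r_j\circ\rho_v$, which is a sum of characters. The Hodge--Tate weights are the numbers $e\cdot\omega(\sigma(\mu))$, $\omega\in\Omega_j$, which are distinct multiples of $e$. This proves (2) at the place of $L$ below $w$, for all $j$. The other places above $v$ follow by conjugation, which permutes the $r_j$.

For (1), note that $\rho(c)$ and $\rho_0(c)$ are involutions with the same reduction. As $p$ is odd, they are conjugate under the kernel of $H(\mathcal O)\to H(k)$. Thus $\rho(c)=g\theta g^{-1}$ with $g\in H(\mathcal O)$. By Lemma \ref{L:form}, the form $\langle r_j(g)^{-1}x,r_j(g)^{-1}y\rangle$ has the required property.

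\vskip 5pt
\emph{Passage to $\ell$.} Fix an isomorphism $\Qp\cong\Ql$. Let $s_j$ be the corresponding $\ell$-adic member of the compatible system of $r_j\circ\rho|_{\Gal_L}$. It is motivic. Let $G\subseteq\prod_jGL(V_j)$ be the Zariski closure of the image of $s=\bigoplus_j s_j$. It is reductive because $s$ is semisimple. By the \v Cebotarev theorem, $\ch(G)$ and $\ch(H)$ have the same closure. Strict compatibility at a place above $v_0$ shows that the monodromy operator of $s_j$ has the Jordan type of $N_0$ on $V_j$. The monodromy operator of $s$ lies in the Lie algebra of $G$. So Proposition \ref{P:recognize} identifies $G$ with $H$, acting on $V_j$ by $r_j$.

Let $\sigma\in\Gal_F$, and let $j\mapsto j'$ be the permutation of $J$ given by the class of $\rho(\sigma)$ in $\Out(H)$. The conjugate of $r_j\circ\rho|_{\Gal_L}$ by $\sigma$ is isomorphic to $r_{j'}\circ\rho|_{\Gal_L}$. Comparing traces of Frobenius elements, we get $s_j^{\sigma}\cong s_{j'}$.

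Let $\cH'$ be the Zariski closure of the image of the motivic representation $\Ind_L^F s$. The restriction of this representation to $\Gal_L$ is a multiple of $s$, and $\Gal(L/F)$ permutes the summands of the induction simply transitively. Hence $\cH'$ has the identity component $H$ and the component field $L$. The image of $\sigma$ in $\cH'$ acts on $J$ by $j\mapsto j'$. Since $\Out(H)$ is faithful on $J$, it has the same class in $\Out(H)$ as $\rho(\sigma)$.
\end{proof}

\begin{cor}\label{C:connected}
The group $H$ occurs over every CM field $K$.
\end{cor}
\begin{proof}
Let $F$ be the maximal totally real subfield of $K$. Take $\Gamma=1$, and $W_0$ as in Lemma \ref{L:solvable}. Then $L=K$, and it remains to find a totally real extension $M_0/F$ with the solvable group $\tilde W_0$. We use a standard device. Write $\tilde W_0=A/B$ with $A$ free of finite rank, and let $B^2$ be the subgroup generated by the squares of elements of $B$. The finite group $A/B^2$ is solvable, so it is a Galois group over $F$ by Shafarevich's theorem \cite[\S 9.6]{NSW}.

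Let $x\in\tilde W_0$ have order $2$. The inverse image of $\langle x\rangle$ in $A$ is free, so its map onto $\langle x\rangle\cong\bbZ/2\bbZ$ lifts to $\bbZ/4\bbZ$. The lift kills $B^2$. Hence no element of $A/B^2$ above $x$ has order $2$. It follows that all complex conjugations are trivial in $\tilde W_0$.
\end{proof}

\begin{cor}\label{C:outer}
There is a reductive group with identity component $H$ that maps onto $\Aut(H)$, and that occurs over a totally real field with a CM component field.
\end{cor}
\begin{proof}
Let $\Gamma$ be the group of all pinned automorphisms, and $W_0=W$. Embed $\tilde W_0\rtimes\Gamma$ in a symmetric group $S_d$. Let $M_0/\bbQ$ be a totally real extension with group $S_d$, and $F$ the fixed field of $\tilde W_0\rtimes\Gamma$. Apply Proposition \ref{P:main} with $K=F(i)$.
\end{proof}

\section{Groups with trivial center}

In this section $H$ is simple of type $G_2$, $F_4$ or $E_8$. Thus $H=\Aut(H)$. Let $U=\bbP^1_{\bbQ}\setminus\{0,1,\infty\}$. For $G_2$ and $E_8$, the family used below was constructed directly in \cite{DR} and \cite{Yu}. To treat the three types together, we quote the following two results. The first is due to Guralnick and Malle \cite{GM} for $G_2$ and $E_8$, and to Guralnick, L\"ubeck and Yu \cite{GLY} for $F_4$.

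\begin{theorem}\label{T:triples}
There are a class $C_1$ of involutions and non-trivial unipotent classes $C_2$, $C_3$ in $H$, of types independent of the characteristic, with the following property. For all large primes $p$, the triples in $C_1\times C_2\times C_3$ over $\bar\bbF_p$ with product $1$ form a single orbit under conjugation, and each triple generates a conjugate of $H(\bbF_p)$.
\end{theorem}

\begin{theorem}[\cite{Fa}]\label{T:rigid}
Consider an irreducible $H$-local system on $U(\bbC)$ with quasi-unipotent local monodromy. Assume that it is rigid, i.e. it has no non-trivial deformation preserving the local conjugacy classes. Let $\mathcal V$ be the local system attached to it by a representation of $H$. Then there are a Zariski dense open set $U'\subseteq U_{\bbC}$ and a smooth projective morphism $f:Y\to U'$ such that $\mathcal V|_{U'}$ is a subquotient of $\bigoplus_i R^if_*\bbC$.
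\end{theorem}

\begin{prop}\label{P:centerless}
Every homomorphism $\varphi:\Gal_{\bbQ}\to S_k$ lifts to a motivic homomorphism $\Gal_{\bbQ}\to(H\wr S_k)(\Ql)$ such that the Zariski closure of the image contains $H^k$.
\end{prop}
\begin{proof}
For large $p$, the triples in Theorem \ref{T:triples} exist, are all conjugate, and act irreducibly on $\fh$. This is a first order statement, so it holds over every algebraically closed field of characteristic $0$. There the closure of the group generated by a triple has a non-zero Lie algebra, since it contains a non-trivial unipotent element. By irreducibility the closure is $H$.

Thus we have a rigid $H$-local system, with coefficients in $\bar\bbQ$ and dense monodromy. Apply Theorem \ref{T:rigid} to the local system $\mathcal V$ attached to $\fh$. By Deligne's semisimplicity theorem, $\mathcal V|_{U'}$ is a direct summand of $\bigoplus_iR^if_*\bar\bbQ$. We may assume that $U'$ and $f$ are defined over a number field $E$. Indeed, spread them out over a variety over $\bar\bbQ$, shrink it until the family is topologically locally trivial, and take a closed fiber.

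Let $\mathcal Y=\bigoplus_iR^if_*\Ql$. Since $\mathcal V\otimes\Ql$ is a summand of $\mathcal Y$, its monodromy extends to a continuous homomorphism $\eta:\pi_1(U_{\bar\bbQ})\to H(\Ql)$. An element $\sigma\in\pi_1(U)$ conjugates each of the three standard generators of $\pi_1(U_{\bar\bbQ})$ to a conjugate of a power of itself, with exponent in $\hat\bbZ^{\times}$. Such powers preserve the classes $C_i$. Therefore $\eta(\sigma\,\cdot\,\sigma^{-1})$ is the conjugate of $\eta$ by a unique element $\eta(\sigma)$ of $H(\Ql)$. This extends $\eta$ to $\pi_1(U)$. The extension is continuous, because $H$ maps isomorphically onto the orbit of the triple.

Now $\mathcal V$ is an $\ell$-adic local system on $U$. The space $A$ of homomorphisms from $\mathcal V$ to $\mathcal Y$ over $U'_{\bar\bbQ}$ is a non-zero representation of $\Gal_E$, and $\mathcal V\otimes A\subseteq\mathcal Y$. Hence $\mathcal V\otimes\mathcal V^{\vee}$ is a subquotient of $\mathcal Y\otimes\mathcal Y^{\vee}$. So is $\mathcal V$, since $\fh\subset\mathrm{End}(\fh)$. It follows that the fiber of $\mathcal V$ at every closed point of $U'$ is motivic.

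Let $X$ be the twist of $U^k$ by $\varphi$. It is an open subset of an affine space over $\bbQ$. The $k$ pull-backs of $\eta$ to $U^k$ are permuted by $S_k$. So they give a homomorphism $\pi_1(X)\to(H\wr S_k)(\Ql)$ above $\varphi$, whose geometric image is dense in $H^k$. By Hilbert's irreducibility theorem for $\ell$-adic Lie groups \cite[\S 10.6]{Se2}, the specializations at a Zariski dense set of points of $X(\bbQ)$ have the same image as $\pi_1(X)$. Choose such a point whose $k$ coordinates lie in $U'(\bar\bbQ)$. Over a finite extension, the faithful representation $\fh^{k}$ of this specialization is a sum of fibers of $\mathcal V$. Hence the specialization is motivic.
\end{proof}

\section{Arbitrary reductive groups}

We begin with connected groups over a given field.

\begin{theorem}\label{T:connected}
Let $\ell$ be any prime. Let $K$ be a number field containing a CM field, and $K^{\cm}$ its largest CM subfield. A connected reductive group $G$ over $\Ql$ occurs over $K$ if and only if
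\[
\dim Z(G)\leq 1+\frac{[K^{\cm}:\bbQ]}{2}.
\]
\end{theorem}
\begin{proof}
Let $r=\dim Z(G)$. Then $\bbG_m^r$ is a quotient of $G$, so the condition is necessary by Lemma \ref{L:tori}. Conversely, $G$ is a quotient of a group
\[
H\times G_2^{a}\times F_4^{b}\times E_8^{c}\times\bbG_m^r,
\]
with $H$ as in Section 3. A connected group that occurs over a subfield of $K$ occurs over $K$. So each of the five factors occurs over $K$, by Corollary \ref{C:connected}, Proposition \ref{P:centerless} with $\varphi$ trivial, and Lemma \ref{L:tori}. Their product occurs by Lemma \ref{L:product}.
\end{proof}

Proposition \ref{P:main} does not identify the group $\cH'$ as an extension of its component group by $H$. The following lemma makes this unnecessary.

\begin{lemma}\label{L:universal}
Let $G$ be a reductive group, and $D$ the simply connected cover of the derived group of $G^{\circ}$. Let $\mathcal D$ be any algebraic group with identity component $D$ that maps onto $\Aut(D)$. Then, for some $r\geq 1$, the group $G$ is a quotient of a closed subgroup of finite index in $\mathcal D\times(\bbG_m\wr S_r)$.
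\end{lemma}
\begin{proof}
Conjugation gives a map $G\to\Aut(D)$. Let $P$ be the fiber product of $G$ and $\mathcal D$ over $\Aut(D)$. The projection $P\to G$ is surjective with finite kernel. The diagonal copy of $D$ is normal in $P$, and the identity component of $N=P/D$ is a torus. The map $P\to\mathcal D\times N$ is injective. By comparing dimensions, its image has finite index.

It remains to write $N$ as a quotient of a subgroup of finite index in $\bbG_m\wr S_r$. By a lemma of Borel and Serre \cite[Lemme 5.11]{BS}, $N=N^{\circ}\Pi$ for a finite subgroup $\Pi$. Choose generators $\mu_1,\ldots,\mu_s$, $s\geq 1$, of the cocharacter lattice of $N^{\circ}$, and put $r=s|\Pi|$. The map
\[
\bbG_m^r\to N^{\circ},\qquad (t_{\pi,i})\mapsto\prod_{\pi\in\Pi}\prod_{i=1}^s\pi\,\mu_i(t_{\pi,i})\,\pi^{-1},
\]
is surjective. It is $\Pi$-equivariant, where $\Pi$ permutes the coordinates freely. Hence $N$ is a quotient of $\bbG_m^r\rtimes\Pi\subseteq\bbG_m\wr S_r$.
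\end{proof}

\begin{theorem}\label{T:all}
Let $\ell$ be any prime, and $G$ any reductive group over $\Ql$, connected or not. Then there are a CM field $K$ and a motivic homomorphism $\Gal_K\to G(\Ql)$ with Zariski dense image.
\end{theorem}
\begin{proof}
Write $D=H\times G_2^a\times F_4^b\times E_8^c$, with $H$ as in Section 3. Let $\cH'$ be the group given by Corollary \ref{C:outer}. It occurs over a totally real field $F$, with a CM component field $L$. (If $H$ is trivial, take $\cH'$ trivial and $F=L=\bbQ$.) The group
\[
\mathcal D=\cH'\times(G_2\wr S_a)\times(F_4\wr S_b)\times(E_8\wr S_c)
\]
has the identity component $D$ and maps onto $\Aut(D)$. Let $r$ be as in Lemma \ref{L:universal}.

Choose an imaginary quadratic field $K_0$ not contained in $L$. Then $\cH'$ occurs over $K_1=FK_0$. Next, choose totally real Galois extensions of $\bbQ$ with the groups $S_a$, $S_b$, $S_c$ and $S_r$, each linearly disjoint from the compositum of $LK_0$ and the preceding ones. Apply Proposition \ref{P:centerless} to the first three, Lemma \ref{L:tori} (2) to the last one, and restrict to $\Gal_{K_1}$. By Lemma \ref{L:product}, the group $\mathcal D\times(\bbG_m\wr S_r)$ occurs over $K_1$. Its component field $L_1$ is the compositum of $LK_0$ and totally real fields, so it is a CM field.

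By Lemma \ref{L:universal}, $G$ occurs over a field $K$ between $K_1$ and $L_1$. Since $K_1$ and $L_1$ are CM fields, so is $K$.
\end{proof}

\end{document}
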